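\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{assumption}[Thm]{Assumption}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pd}{\partial}
\newcommand{\osc}{\operatorname{osc}}

\title{Anomalous Scaling for the Two-Dimensional Navier--Stokes\\ and Euler Equations with Friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

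\begin{document}
\maketitle

\begin{abstract}
We prove that the vorticity is intermittent in statistically stationary solutions of the two-dimensional Navier--Stokes and Euler equations with linear friction. This was predicted in 2000 by Bernard and by Nam, Ott, Antonsen and Guzdar. The friction coefficient is any positive number, the force acts on finitely many Fourier modes, and all bounds are uniform in the viscosity. For a force that is white in time, a typical vorticity increment over a distance $r$ is $O(r^{h})$ for some $h>0$. Its $p$-th moment, however, is at least $r^{Z(p)}$ above a viscous cutoff, where $Z(p)/p\to0$. One can take $Z(p)=C\sqrt p$ if the lowest modes are forced. In particular the flatness factors of high order diverge. For a class of bounded forces we obtain two-sided power-law bounds with positive exponents that cannot be linear in $p$, and we place the mean energy spectrum between two power laws steeper than $k^{-3}$. The lower bounds use the low-mode shift of the noise that Glatt-Holtz and Mondaini employed for Hamiltonian Monte Carlo.
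\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The small scales of a turbulent fluid are usually not a rescaled copy of the large ones. Increments over a short distance are small most of the time and occasionally very large, so that their moments of different orders follow unrelated power laws. This is called intermittency, or anomalous scaling \cite{Fri}. It has been proved for the Burgers equation \cite{Bor}. We are not aware of a proof for stationary measures of the incompressible Navier--Stokes or Euler equations under a fixed smooth random force.

One of the most definite predictions concerns two-dimensional flow with linear (Ekman) friction, the standard model for thin fluid layers \cite{BE,Kup}. Without friction, the theory of Kraichnan and Batchelor \cite{Kra,Bat} gives the energy spectrum $k^{-3}$ at scales finer than the forcing. Bernard \cite{Ber} and Nam, Ott, Antonsen and Guzdar \cite{NOAG} argued that friction steepens this spectrum to $k^{-3-\xi}$ with $\xi>0$, and that it makes the vorticity intermittent. The argument treats the fine-scale vorticity as a passive scalar with a finite lifetime, for which see \cite{Che}. Simulations support both conclusions \cite{BCMV,TOAG}. The analogy with a passive scalar is not always valid, however. If the forced modes all have the same length, there is a smooth Gaussian stationary solution.

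The rigorous theory has so far addressed other questions. Constantin and Ramos \cite{CR}, and Bessaih and Ferrario \cite{BF14} for random forces, showed that friction rules out anomalous dissipation of enstrophy; see also \cite{GSV}. Stationary measures for the inviscid equation were constructed on bounded vorticities in \cite{BF20}. Conditional third-order flux laws appear in \cite{BCPW}. Recently Bai, Feng and Zhao \cite{BFZ} obtained a uniform $W^{1,\infty}$ bound and exponential mixing for bounded noise and sufficiently large friction. For a passive scalar at fixed Reynolds number, the Batchelor spectrum was established in \cite{BBP}.

In this paper we prove that the vorticity is intermittent for every positive friction. The method for the lower bounds comes from the analysis of Hamiltonian Monte Carlo by Glatt-Holtz and Mondaini \cite{GM}, which belongs to the theory of generalized couplings \cite{HMS,BKS}. They shift the Gaussian input within a finite-dimensional space, let the remaining modes contract by themselves, and pay for the shift in relative entropy. They do this to make two copies of a chain approach each other. We do it to hold the fluid near a hyperbolic flow for a time proportional to $\log(1/r)$. The exponential of the cost is then a power of $r$.

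\subsection{Overview of the Main Results}

On $\TT^2=\RR^2/(2\pi\ZZ)^2$ consider
\begin{align}\label{eq:main}
 d\omega+(u\cdot\nabla\omega+\alpha\omega-\nu\Delta\omega)\,dt=dW,\qquad u=K\omega:=\nabla^\perp\Delta^{-1}\omega .
\end{align}
Here $\omega$ has mean zero, $\alpha>0$ and $\nu\in[0,1]$. The process $W$ is a nondegenerate Brownian motion in
\begin{align*}
 E=\operatorname{span}\{\cos k\cdot x,\ \sin k\cdot x:\ k\in\cK\},
\end{align*}
where $\cK=-\cK$ is a finite subset of $\ZZ^2\setminus\{0\}$.

Let $\mu$ be a stationary measure. Draw independently $\omega\sim\mu$, a uniform point $x\in\TT^2$ and a uniform vector $y$ in the disc of radius $r$. The increment, the structure functions and the mean enstrophy above wave number $N$ are
\begin{align*}
 \delta_r\omega=\omega(x+y)-\omega(x),\qquad S_p(r)=\E|\delta_r\omega|^p,\qquad
 \mathcal Z(N)=\sum_{|k|>N}\E|\hat\omega_k|^2 .
\end{align*}
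An energy spectrum $k^{-3-\xi}$ corresponds to $\mathcal Z(N)\sim N^{-\xi}$, and we always understand bounds on the spectrum in this cumulative sense. Normal scaling means that the quantities $S_p(r)^{1/p}$ stay comparable as $r\to0$. The prediction is instead that $S_p(r)\sim r^{\zeta_p}$, with
\begin{align}\label{eq:prediction}
 \zeta_p=\min\Big\{p,\ \inf_{\lambda>0}\frac{G(\lambda)+p\alpha}{\lambda}\Big\}.
\end{align}
Here $G$ is the large deviation rate of the finite-time Lagrangian stretching exponent \cite{NOAG,BCMV}. If $G$ grows quadratically, then $\zeta_p$ grows like $\sqrt p$.

The following is a short form of Theorem \ref{thm:main}.

\begin{Thm}\label{thm:intro}
Let $\alpha>0$. Suppose that $\cK$ generates $\ZZ^2$ and contains two vectors of different length. There are $h_*>0$, $p_0>2$ and a function $Z$ with $Z(p)/p\to0$ as $p\to\infty$, such that the following holds for every $\nu\in[0,1]$ and every stationary measure of \eqref{eq:main}.
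\begin{itemize}
\item[(i)] Almost surely $\omega\in C^{h_*}$, and the median of $|\delta_r\omega|$ is at most $Cr^{h_*}$.
\item[(ii)] For $p\ge1$ and $\nu^{1/50}\le r\le r_p$ we have $S_p(r)\ge r^{Z(p)}$.
\item[(iii)] For $p\ge p_0$ and the same $r$, we have $S_p(r)/S_2(r)^{p/2}\ge c_p(\log(1/r))^{p/2-1}$.
\end{itemize}
The positive constants $C,r_p,c_p$ do not depend on $\nu$ or on the measure. If $(1,0),(0,1)\in\cK$, one can take $Z(p)=C\sqrt p$.
\end{Thm}

For bounded forces we obtain more. Theorem \ref{thm:bounded} gives $S_q(r)\le Cr^{h_*q}$ for small $q$ and $S_p(r)\ge r^{h_*p/2}$ for large $p$. It also gives $N^{-C}\le\mathcal Z(N)\le CN^{-c}$. So in that setting both the steepened spectrum and the nonlinearity of the exponents hold at the level of power laws.

We do not prove the formula \eqref{eq:prediction}, nor that the limits defining $\zeta_p$ exist. The order $p_0$ may be large. For white noise, our power-law upper bound concerns individual samples and not their mean. Section \ref{sec:outlook} discusses these points.

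\subsection*{Overview of the Proof}

For (ii) we follow three steps of \cite{GM}, with the cellular flow $\Omega=\lambda(\cos x_1-\cos x_2)$ in the role of the second copy.

First, we shift the noise inside $E$ so as to sustain $\Omega$ against friction. Second, we show that the other modes follow. The difference between enstrophy and energy is conserved by the nonlinearity and does not see the lowest modes. This gives a contraction in a norm that weights low and high modes differently, however large $\lambda$ is. Third, we estimate the cost, which is a constant $I(\lambda)$ per unit time.

While the flow stays near $\Omega$, a hyperbolic point compresses a small bump of vorticity at a rate comparable to $\lambda$. The amplitude of the bump decays only at rate $\alpha$. After a time $T\approx2\lambda^{-1}\log(1/r)$ there is a jump of size $e^{-\alpha T}$ across a distance $r$. The result is
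\begin{align}\label{eq:Z}
 Z(p)=34+2\inf_{\lambda\ge\lambda_1}\frac{I(\lambda)+p\alpha}{\lambda}
\end{align}
for a suitable $\lambda_1$, which has the same form as \eqref{eq:prediction}.

For (i) we need a bound on $\|\nabla u\|_{L^\infty}$ that does not grow in time. The usual logarithmic estimate provides one only when the friction is large. We use the fact that the stretching at a given scale is governed by the vorticity at coarser scales. This leads to a modulus of continuity that is propagated for every $\alpha>0$. Finally, (iii) follows from (i), (ii) and H\"older's inequality.

\subsection*{Organization of the Manuscript}

Section \ref{sec:prelim} fixes the setting. Section \ref{sec:det} contains the deterministic estimates. In Section \ref{sec:lyap} we prove the regularity of typical samples, and in Section \ref{sec:shift} we construct the shifts and estimate their cost. The main theorem is proved in Section \ref{sec:main}. Section \ref{sec:bounded} treats bounded forces.

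\section{Preliminaries}\label{sec:prelim}

Constants $C,c>0$ may depend on $\alpha$ and on the law of the force. They never depend on $\nu$ or on the stationary measure.

\subsection{The Gaussian forcing}

Let $\cK_0=\cK$ and $\cK_{n+1}=\cK_n\cup\{k+l:\ k,l\in\cK_n,\ k^\perp\cdot l\ne0,\ |k|\ne|l|\}$. The following is assumed throughout.

\begin{assumption}\label{ass:sat}
$\bigcup_n\cK_n=\ZZ^2\setminus\{0\}$.
\end{assumption}

By \cite[Section 4]{HM}, this holds if $\cK$ generates $\ZZ^2$ and contains two vectors of different length.

\begin{Rmk}
Some hypothesis of this kind is needed. If all vectors in $\cK$ have the same length, the nonlinearity vanishes on $E$. There is then a Gaussian stationary measure on $E$, for which $S_p(r)\asymp r^p$ for all $p$.
\end{Rmk}

Let $|\cdot|_E$ be the Euclidean norm in which $W$ is a standard Brownian motion. For a continuous path $\beta$ in $E$ put $\beta^{(0)}=\beta$ and $\beta^{(j+1)}_t=\int_0^t\beta^{(j)}_sds$. Define
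\begin{align*}
 A_{\varrho,T}=\{\beta:\ |\beta^{(j)}_t|_E\le\varrho^{2j+1}\text{ for }0\le t\le T,\ j=0,1,2\}.
\end{align*}
The next lemma combines Borell's shift inequality with a crude small ball estimate. Sharp small ball estimates can be found in \cite{CL}.

\begin{Lem}\label{lem:cost}
For $\varrho\in(0,1]$, $T\ge1$ and $g\in L^2(0,T;E)$,
\begin{align*}
 \Prb\Big(W-\int_0^\cdot g\,ds\in A_{\varrho,T}\Big)\ge\exp\Big(-\frac12\int_0^T|g|_E^2\,ds-\frac{CT}{\varrho^2}\Big).
\end{align*}
\end{Lem}

\begin{proof}
Let $A$ be any symmetric Borel set of paths. By the Cameron--Martin formula,
\begin{align}\label{eq:shift}
 \Prb\Big(W-\int_0^\cdot g\in A\Big)=e^{-\frac12\int|g|_E^2}\,\E\Big[1_A(W)\cosh\int\langle g,dW\rangle_E\Big]\ge e^{-\frac12\int|g|_E^2}\,\Prb(W\in A).
\end{align}
Here $\frac12\int|g|_E^2$ is the relative entropy of the shift. By Brownian scaling, it remains to show that $\Prb(W\in A_{1,n})\ge e^{-Cn}$ for $n\in\NN$.

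The triple $Y=(W^{(0)},W^{(1)},W^{(2)})$ is a Markov process that solves a controllable linear system. Hence there is $a\in(0,1/2)$ with the following property. Each starting point with $|Y_0|\le a$ can be steered to $0$ in unit time, along a path of size at most $1/2$, by a shift with $\int|g|_E^2\le1$. Apply \eqref{eq:shift} to the event that the process started at $0$ has size at most $a$ on $[0,1]$. We find that, uniformly in $|Y_0|\le a$, there is a positive probability that $\sup_{[0,1]}|Y|\le1$ and $|Y_1|\le a$. Now iterate.
\end{proof}

\subsection{The Biot--Savart law}

We use normalized Lebesgue measure on $\TT^2$ and set $\|\omega\|_{H^{-1}}=\|K\omega\|_{L^2}$. The projections onto the modes $|k|\le N$ and $|k|>N$ are $\Pi_N$ and $\Pi^N$. We write $B(f,g)=Kf\cdot\nabla g$, so that $B(f,f)=0$ for every eigenfunction $f$ of $\Delta$. For $0<\sigma<1$ and $L\ge0$ put
\begin{align*}
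 \|v\|_{C^\sigma}=\|v\|_{L^\infty}+\sup_{x\ne y}\frac{|v(x)-v(y)|}{(|x-y|\wedge1)^\sigma},\qquad
 \osc(v,L)=\operatorname*{ess\,sup}_{|x-y|\le e^{-L}}|v(x)-v(y)| .
\end{align*}

\begin{Lem}
For bounded $v$ with mean zero,
\begin{gather}
 |Kv(x)-Kv(y)|\le Ce^{-L}\Big(\|v\|_{L^\infty}+\int_0^L\osc(v,l)\,dl\Big)\quad\text{if }|x-y|=e^{-L}\le1,\label{eq:BS1}\\
 \|\nabla Kv\|_{L^\infty}\le C\sum_{j\ge0}\osc(v,j)\le\frac C\sigma\|v\|_{C^\sigma},\qquad
 \|Kv\|_{C^{1/2}}\le C\|v\|_{L^4}.\label{eq:BS2}
\end{gather}
\end{Lem}

\begin{proof}
Let $v=\sum_{j\ge0}v_j$ be a smooth Littlewood--Paley decomposition, with $v_j$ at frequency about $e^j$. The kernels have integral zero and decay rapidly, so $\|v_j\|_{L^\infty}\le C\osc(v,j)$. Hence
\begin{align*}
 e^j\|Kv_j\|_{L^\infty}+\|\nabla Kv_j\|_{L^\infty}\le C\osc(v,j).
\end{align*}
For \eqref{eq:BS1}, use the bound on the gradient when $j\le L$ and the bound on the function when $j>L$. The first part of \eqref{eq:BS2} follows by summation. The second follows from the Calder\'on--Zygmund and Morrey inequalities.
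\end{proof}

\subsection{Well-posedness and stationary measures}

For every $W\in C([0,\infty);E)$ with $W_0=0$, and every $\omega_0\in L^\infty$, equation \eqref{eq:main} has a unique weak solution that is bounded on bounded time intervals. For $\nu>0$ it is smooth in $x$ at positive times. For $\nu=0$ this is Yudovich's theory, and the flow of $u$ consists of measure-preserving homeomorphisms \cite{MB,BF20}.

For Brownian $W$ the solutions form a Markov process. A \emph{stationary measure} is an invariant Borel probability measure on $H^{-1}$ that is concentrated on $L^\infty$. Such measures exist \cite{BF14,BF20}. We do not need them to be unique.

We use the following classical facts.

\begin{Prop}\label{prop:classical}
Let $0<\sigma<h<1$ and $T>0$.
\begin{itemize}
\item[(i)] Let $\nu=0$, and let $(\omega_0,W)$ range over a bounded subset of $C^h\times C([0,T];E)$. Then $\sup_{t\le T}\|\omega_t\|_{C^h}$ is bounded, and $(\omega_0,W)\mapsto\omega_T\in C^\sigma$ is uniformly continuous.
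\item[(ii)] For $\nu=0$ and fixed $W$, smooth data give smooth solutions. These depend continuously on the data in the $C^\infty$ topology, uniformly on $[0,T]$.
\item[(iii)] Let $\omega^\nu$ and $\omega^0$ be the viscous and inviscid solutions with the same $W$ and the same datum in $C^h$. Then
\begin{align}\label{eq:visc}
 \|\omega^\nu_T-\omega^0_T\|_{H^{-1}}^2\le\nu\exp\Big(2\int_0^T\|\nabla u^0\|_{L^\infty}dt\Big)\int_0^T\|\omega^0\|_{L^2}^2dt .
\end{align}
\end{itemize}
\end{Prop}

\begin{proof}
For $\nu=0$, the function $\omega-W$ solves a damped transport equation with source $-u\cdot\nabla W-\alpha W$. Gr\"onwall's inequality bounds it in $L^\infty$. The estimate $\|\nabla u\|_{L^\infty}\le C_h(1+\|\omega\|_{L^\infty})\log(2+\|\omega\|_{C^h})$ then bounds it in $C^h$ and in higher norms, as in \cite{MB}. The energy estimate for the difference of two velocities gives Lipschitz dependence in $H^{-1}$. Interpolation yields (i) and (ii).

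For (iii), the difference $w=u^\nu-u^0$ satisfies
\begin{align*}
 \tfrac12\tfrac d{dt}\|w\|_{L^2}^2\le\|\nabla u^0\|_{L^\infty}\|w\|_{L^2}^2+\nu\|\omega^0\|_{L^2}\|\nabla w\|_{L^2}-\nu\|\nabla w\|_{L^2}^2 .
\end{align*}
The last two terms add up to at most $\frac\nu4\|\omega^0\|_{L^2}^2$.
\end{proof}

Finally, a bounded solution of
\begin{align}\label{eq:v}
 \pd_tv+u\cdot\nabla v+\alpha v-\nu\Delta v=f
\end{align}
satisfies, for $s<t$ and almost every $x$,
\begin{align}\label{eq:FK}
 v_t(x)=\E'\Big[e^{-\alpha(t-s)}v_s(X^x_s)+\int_s^te^{-\alpha(t-s')}f_{s'}(X^x_{s'})\,ds'\Big].
\end{align}
Here $X^x_s=x-\int_s^tu(s',X^x_{s'})ds'+\sqrt{2\nu}\,b_{t-s}$, and $\E'$ averages over an auxiliary planar Brownian motion $b$. We use the same $b$ for all $x$, so it cancels in $X^x-X^y$. This is why the estimates on oscillations below do not depend on $\nu$.

\section{A Priori Bounds for the Pathwise Dynamics}\label{sec:det}

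\subsection{A modulus of continuity for arbitrary friction}

In this subsection $\omega=v+z$, where $z$ is a continuous path in $E$ and $v$ solves \eqref{eq:v} with $u=K\omega$. We suppose that numbers $H_k\ge1$ are given with
\begin{align}\label{eq:Hk}
 \sup_{[k,k+1]}\big(\|v\|_{L^\infty}+|z|_E\big)\le H_k,\qquad\int_k^{k+1}\|f\|_{C^{1/2}}dt\le H_k .
\end{align}
The use of a specially designed modulus of continuity is in the spirit of \cite{KNV}.

\begin{Lem}\label{lem:barrier}
There are $A,C_1\ge1$, depending only on $\alpha$ and $(E,|\cdot|_E)$, with the following property. Let $k_0\in\ZZ$ and $t\ge k_0$, and suppose that $H_k\le H$ for $k_0\le k\le t$. Then
\begin{align*}
 \osc(v_t,L)\le AH\exp\big(-\alpha\min\{t-k_0,\ Le^{-C_1H}\}\big)\quad\text{for all }L\ge0 .
\end{align*}
\end{Lem}

\begin{proof}
Take $k_0=0$ and $A=3+(1-e^{-\alpha})^{-1}$. By \eqref{eq:BS1} there is $C_0$ such that
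\begin{align}\label{eq:stretch}
 |u_s(x)-u_s(y)|\le C_0e^{-L}\Big(H+\int_0^L\osc(v_s,l)\,dl\Big)\quad\text{if }|x-y|=e^{-L}\le1,\ 0\le s\le t.
\end{align}
Define $\Lambda$ by
\begin{align*}
 \Lambda(0)=0,\qquad\Lambda'(0)=(C_0+4\alpha)H,\qquad\Lambda''(\tau)=C_0AHe^{\alpha}e^{-\alpha\tau}\Lambda'(\tau).
\end{align*}
Since $e^{-\alpha\tau}$ is integrable, we have $4\alpha\le\Lambda'\le e^{C_1H}$ for a suitable $C_1$. We claim that
\begin{align}\label{eq:claim}
 \osc(v_s,\Lambda(\tau))\le AHe^{-\alpha\tau}\quad\text{for }0\le\tau\le s\le t .
\end{align}
The lemma follows on taking $s=t$ and $\tau=\min\{t,Le^{-C_1H}\}$, because then $\Lambda(\tau)\le L$.

The claim is clear for $\tau=0$. Suppose it holds for $\tau\le n$. Since $\osc(v,\cdot)$ is nonincreasing, it holds for $\tau\le n+1$ with an extra factor $e^\alpha$. Substituting $l=\Lambda(\tau')$, we get for $\tau\le\min\{s,n+1\}$
\begin{align}\label{eq:strict}
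 C_0\Big(H+\int_0^{\Lambda(\tau)}\osc(v_s,l)\,dl\Big)\le C_0H+\int_0^\tau\Lambda''<\Lambda'(\tau).
\end{align}
Fix such $\tau$ and $s$. Run the characteristics backward from two points at distance at most $e^{-\Lambda(\tau)}$ at time $s$. For $0\le a\le\tau$, their distance at time $s-a$ is at most $e^{-\Lambda(\tau-a)}$. Indeed, whenever equality holds, \eqref{eq:stretch} and \eqref{eq:strict}, applied at $(s-a,\tau-a)$, show that the distance grows strictly more slowly in $a$ than this bound.

Now \eqref{eq:FK}, \eqref{eq:Hk} and $\Lambda(\tau-a)\ge4\alpha(\tau-a)$ give
\begin{align*}
 \osc(v_s,\Lambda(\tau))\le2He^{-\alpha\tau}+\int_0^\tau e^{-\alpha a}e^{-2\alpha(\tau-a)}\|f_{s-a}\|_{C^{1/2}}\,da\le AHe^{-\alpha\tau}.
\end{align*}
This proves \eqref{eq:claim} for $\tau\le n+1$.
\end{proof}

The next result replaces the uniform bound on $H_k$ by a bound on time averages. Put $\theta=6C_1$.

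\begin{Prop}\label{prop:holder}
For each $\Gamma\ge1$ there are $h\in(0,1/2)$ and $C$ with the following property. Suppose that \eqref{eq:Hk} holds for all $k<0$ and that, for some integer $m\ge1$,
\begin{align}\label{eq:avg}
 \sum_{k=-n}^{-1}e^{\theta H_k}\le\Gamma n\quad\text{for all }n\ge m .
\end{align}
Then $\|\omega_0\|_{C^h}\le e^{Cm}$.
\end{Prop}

\begin{proof}
We may assume that $m$ exceeds a constant depending on $\Gamma$. Let $\rho_k=e^{2C_1H_k}$, so that $\rho_k^3\le\Gamma\max\{|k|,m\}$. Call $k$ \emph{active} at time $t<0$ if $k\le t\le k+1+\rho_k$. Let $D_t$ be the largest $\rho_k$ among the active $k$.

Let $L\ge D_t$ and $k_0=\lfloor t-L\rfloor$. Every $k$ with $k_0\le k\le t$ has $\rho_k\le L$, since otherwise it would be active with $\rho_k>D_t$. Lemma \ref{lem:barrier} with $H=(\log L)/(2C_1)$ gives
\begin{align*}
 \osc(v_t,L)\le A(\log L)e^{-\alpha\sqrt L}.
\end{align*}
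For $L<D_t$ we use $\osc(v_t,L)\le2H_{\lfloor t\rfloor}\le2D_t$. By \eqref{eq:BS2}, it follows that $\|\nabla u_t\|_{L^\infty}\le CD_t^2$.

Let $n\ge m$. No $k<-2n$ is active during $[-n,0)$, because $1+\rho_k<|k|/2$ for such $k$. Therefore
\begin{align*}
 \int_{-n}^0\|\nabla u\|_{L^\infty}dt\le C\sum_{k=-2n}^{-1}\rho_k^2(1+\rho_k)\le Vn
\end{align*}
for some $V=V(\Gamma)\ge1$. For $L\ge2Vm$ take $n=\lfloor L/(2V)\rfloor$. Backward characteristics that start within $e^{-L}$ of each other stay within $e^{-L/2}$ on $[-n,0]$. Since $\sum_{k=-n}^{-1}H_k\le\Gamma n$, formula \eqref{eq:FK} gives
\begin{align*}
 \osc(\omega_0,L)\le Cn\big(e^{-\alpha n}+e^{-L/4}\big)\le Ce^{-hL},\qquad h=\min\{\alpha/(4V),1/8\}.
\end{align*}
For $L<2Vm$ use $\|\omega_0\|_{L^\infty}\le CH_{-1}\le Cm$.
\end{proof}

\subsection{Contraction toward a cellular flow}

For the rest of this section $\nu=0$, and constants depend only on $\alpha$. For $\lambda$ large put
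\begin{align*}
 \Omega=\lambda(\cos x_1-\cos x_2),\qquad K\Omega=\lambda(\sin x_2,\sin x_1),\qquad\sigma=\frac{\alpha}{4\lambda}.
\end{align*}
The next two proofs fix first a small constant $\kappa>0$, and then a large constant $\lambda_0\ge\max\{16\alpha,\kappa^{-1}\}$. We always take $\lambda\ge\lambda_0$.

\begin{Def}\label{def:adm}
Let $T\ge1$ be an integer. A path $W\in C([0,T];E)$ is \emph{$\lambda$-admissible} if there is a mean zero \emph{corrector} $z\in C([0,T];C^2)$ with the following properties. We have $z_0=0$ and $\|z_T\|_{C^1}\le1$, the path $z-W$ is Lipschitz with values in $C^1$, and the residual
\begin{align*}
 F=\pd_t(W-z)-B(\Omega+z,\Omega+z)-\alpha(\Omega+z)
\end{align*}
satisfies
\begin{align}\label{eq:adm}
 \int_J\big(\lambda\|z\|_{C^2}+\lambda^2\|F\|_{C^1}\big)dt\le\kappa\quad\text{for every unit interval }J\subset[0,T].
\end{align}
\end{Def}

If $\omega$ is the solution driven by such a path, then $v=\omega-\Omega-z$ solves
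\begin{align}\label{eq:pert}
 \pd_tv+u\cdot\nabla v+\alpha v=f,\qquad f:=F-Kv\cdot\nabla(\Omega+z).
\end{align}
The following estimate plays the part of the weighted low/high mode contraction in \cite[Section 3]{GM}. The quadratic form in its proof is the one behind Arnold's stability theorem and Marchioro's theorem \cite{Mar}.

\begin{Prop}\label{prop:contr}
Let $W$ be $\lambda$-admissible, and suppose that $\lambda^2\|v_0\|_{L^2}+\|v_0\|_{C^\sigma}\le\kappa$. Then, for $0\le s\le t\le T$,
\begin{align}\label{eq:contr}
 \|v_t\|_{C^\sigma}\le\kappa^{1/2},\qquad\|Kv_t\|_{C^{1/2}}\le\lambda^{-1},\qquad\int_s^t\|\nabla u\|_{L^\infty}\le2\lambda(t-s)+1 .
\end{align}
\end{Prop}

\begin{proof}
The velocity is Lipschitz by Proposition \ref{prop:classical}. Following \eqref{eq:pert} along characteristics in both directions of time shows that $t\mapsto\|v_t\|_{C^\sigma}$ is continuous. So it suffices to work on an interval $[0,T']$ where $\|v\|_{C^\sigma}\le\kappa^{1/2}$, to prove the other two bounds there, and to improve the first.

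\emph{High modes.} Let $\psi=\Delta^{-1}v$ and $b=\|\Pi_1v\|_{L^2}$. Define $a\ge0$ by
\begin{align*}
 a^2=\langle v,v+\psi\rangle=\sum_k(1-|k|^{-2})|\hat v_k|^2,\qquad\text{so that}\quad\tfrac12\|\Pi^1v\|_{L^2}^2\le a^2\le\|\Pi^1v\|_{L^2}^2 .
\end{align*}
Test \eqref{eq:pert} with $v$ and with $\psi$. The first test is justified by the measure-preserving flow, and the second by $\pd_tv\in L^1_tH^{-1}$. We have $\langle B(v,\cdot),\psi\rangle=0$. Also, for smooth $y$, integration by parts gives $\langle B(y,v),\psi\rangle=\langle Kv\cdot\nabla\Delta^{-1}y,v\rangle$. Since $\Omega+\Delta^{-1}\Omega=0$, the terms containing $\Omega$ cancel, and
\begin{align*}
 \tfrac12\tfrac d{dt}a^2+\alpha a^2=\langle F,v+\psi\rangle-\langle Kv\cdot\nabla(z+\Delta^{-1}z),v\rangle .
\end{align*}
The last term is a quadratic form in $v$. It vanishes on the range of $\Pi_1$, because $B(\Pi_1v,\Pi_1v)=0$. It is therefore bounded by $C\|z\|_{C^2}(a+b)a$. Thus
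\begin{align}\label{eq:high}
 a'+\alpha a\le C\|z\|_{C^2}(a+b)+C\|F\|_{C^1}.
\end{align}

\emph{Low modes.} Equation \eqref{eq:pert} can be written as
\begin{align*}
 \pd_tv+\alpha v=F-B(\Omega+v,\Omega+v)-B(z,v)-B(v,z).
\end{align*}
We have $\|\Pi_1B(y,y')\|_{L^2}\le C\|y\|_{L^2}\|y'\|_{L^2}$ and $B(\Omega+\Pi_1v,\Omega+\Pi_1v)=0$. Since $a,b\le1$, it follows that
\begin{align}\label{eq:low}
 b'+\alpha b\le C_2\lambda a+C\|z\|_{C^2}(a+b)+C\|F\|_{C^1}.
\end{align}
Consider the weighted norm $\mathcal N=b+(1+2C_2/\alpha)\lambda a$. By \eqref{eq:high} and \eqref{eq:low},
\begin{align*}
 \mathcal N'\le\big(-\tfrac\alpha2+C\lambda\|z\|_{C^2}\big)\mathcal N+C\lambda\|F\|_{C^1}.
\end{align*}
For small $\kappa$, \eqref{eq:adm} and Gr\"onwall's inequality give $\mathcal N\le C\kappa/\lambda$. Hence $b\le C\kappa/\lambda$ and $a\le C\kappa/\lambda^2$. By \eqref{eq:BS2} and interpolation,
\begin{align}\label{eq:Kv}
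 \|Kv\|_{C^{1/2}}\le C\|v\|_{L^4}\le C\big(b+a^{1/2}\|v\|_{L^\infty}^{1/2}\big)\le C\kappa^{3/4}\lambda^{-1}.
\end{align}
This proves the second bound in \eqref{eq:contr}.

\emph{The H\"older norm.} By \eqref{eq:BS2}, $\|\nabla u\|_{L^\infty}\le\lambda+C\kappa^{1/2}\lambda+C\|z\|_{C^2}$. This gives the third bound. Along characteristics, the $C^\sigma$ norm is therefore multiplied between times $s$ and $t$ by at most
\begin{align*}
 \exp\Big(\sigma\int_s^t\|\nabla u\|_{L^\infty}-\alpha(t-s)\Big)\le e^{1-\alpha(t-s)/2}.
\end{align*}
By \eqref{eq:Kv},
\begin{align}\label{eq:source}
 \|f\|_{C^\sigma}\le\|f\|_{C^{1/2}}\le C\|F\|_{C^1}+C\kappa^{3/4}(1+\|z\|_{C^2}).
\end{align}
Duhamel's formula now gives $\|v_t\|_{C^\sigma}\le C\kappa^{3/4}$. For small $\kappa$ this is less than $\kappa^{1/2}$.
\end{proof}

\subsection{Formation of a front}

Hyperbolic points are a familiar source of small scales for the Euler equations \cite{Den,Zla}. Those works rely on symmetries, which the noise destroys. We locate the relevant trajectories by the Lyapunov--Perron method instead.

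Let $e_\pm=(1,\pm1)/\sqrt2$. Fix an odd function $\phi\in C_c^\infty(\{|x|<2\})$ that equals $1$ on $\{|x-e_-|\le1/2\}$. Put $\phi_\lambda(x)=c_0\lambda^{-1}\phi(\lambda x)$. We choose $c_0>0$, independently of $\lambda$, so small that $\lambda^2\|\phi_\lambda\|_{L^2}+\|\phi_\lambda\|_{C^\sigma}\le\kappa/2$.

\begin{Prop}\label{prop:front}
Let $W$ be $\lambda$-admissible on $[0,T]$, and suppose that
\begin{align}\label{eq:seed}
 \|\omega_0-\Omega-\phi_\lambda\|_{C^\sigma}\le\lambda^{-3}.
\end{align}
Then \eqref{eq:contr} holds, $\|\omega_T\|_{C^\sigma}\le C\lambda$, and there are points $x^\pm$ with
\begin{align*}
 |x^+-x^-|\le e^{-\lambda T/2},\qquad\omega_T(x^+)-\omega_T(x^-)\ge\lambda^{-2}e^{-\alpha T}.
\end{align*}
\end{Prop}

\begin{proof}
For $\lambda_0$ large, \eqref{eq:seed} implies the hypothesis of Proposition \ref{prop:contr}. This gives the first two assertions.

Let $P_\pm$ be the orthogonal projections onto $e_\pm$. On the disc $|x|\le2/\lambda$ write
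\begin{align*}
 u(t,x)=\lambda(P_+-P_-)x+\cR(t,x).
\end{align*}
By \eqref{eq:BS2} and \eqref{eq:contr}, both $\lambda\sup|\cR(t,\cdot)|$ and the Lipschitz constant of $\cR(t,\cdot)$ on this disc are at most $\ell(t):=C\lambda(\kappa^{1/2}+\|z_t\|_{C^2})$. By \eqref{eq:adm}, for small $\kappa$,
\begin{align}\label{eq:LP}
 \sup_{t\le T}\int_0^Te^{-\lambda|t-s|/2}\ell(s)\,ds\le C\kappa^{1/2}\le\tfrac12 .
\end{align}
Consider the equations
\begin{align*}
 X^\pm_t=\pm\lambda^{-1}e^{-\lambda t}e_-+\int_0^te^{-\lambda(t-s)}P_-\cR(s,X^\pm_s)\,ds-\int_t^Te^{-\lambda(s-t)}P_+\cR(s,X^\pm_s)\,ds .
\end{align*}
By \eqref{eq:LP}, the right side is a contraction on the continuous paths in the disc. Its fixed points $X^\pm$ are trajectories of $u$, and $|\lambda X^\pm_0\mp e_-|\le1/2$. Moreover $D=\sup_te^{\lambda t/2}|X^+_t-X^-_t|$ satisfies $D\le2/\lambda+D/2$. Hence
\begin{align}\label{eq:pair}
 |X^+_t-X^-_t|\le4\lambda^{-1}e^{-\lambda t/2}.
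\end{align}

Let $d_t=v_t(X^+_t)-v_t(X^-_t)$. By \eqref{eq:seed}, $d_0\ge2c_0\lambda^{-1}-2\lambda^{-3}$. By \eqref{eq:pert}, \eqref{eq:source}, \eqref{eq:pair} and \eqref{eq:adm},
\begin{align*}
 |e^{\alpha T}d_T-d_0|\le C\lambda^{-1/2}\int_0^Te^{(\alpha-\lambda/4)t}\big(1+\|z\|_{C^2}+\|F\|_{C^1}\big)dt\le C\lambda^{-3/2}.
\end{align*}
So $d_T\ge c_0\lambda^{-1}e^{-\alpha T}$ if $\lambda_0$ is large. Take $x^\pm=X^\pm_T$. The values of $\Omega+z_T$ at these points differ by at most $Ce^{-\lambda T/2}$. Since $T\ge1$, the result follows after enlarging $\lambda_0$.
\end{proof}

\section{Lyapunov Structure and Typical Regularity}\label{sec:lyap}

We now verify \eqref{eq:avg} for stationary solutions. As in \cite{BF20}, we subtract an Ornstein--Uhlenbeck process with a large damping parameter.

\begin{Prop}\label{prop:typical}
There are $h_*\in(0,1/2)$ and $C$ such that, for every $\nu\in[0,1]$ and every stationary measure $\mu$,
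\begin{align}\label{eq:typical}
 \mu\big(\|\omega\|_{C^{h_*}}>M\big)\le\frac C{\log M}\quad\text{for all }M\ge2 .
\end{align}
\end{Prop}

\begin{proof}
Let $(\omega_t)_{t\in\RR}$ be a stationary solution with marginal $\mu$. Put $Q=(1+\int\omega^4dx)^{1/2}$.

\emph{Step 1: a Lyapunov function.} It\^o's formula gives
\begin{align*}
 d\int\omega^4\le\Big(-4\alpha\int\omega^4+C\int\omega^2\Big)dt+4\langle\omega^3,dW\rangle .
\end{align*}
For $\nu=0$, one applies the formula along each particle path and then integrates over the particles. By concavity of the square root, $dQ\le(-2\alpha Q+C)dt+dM$ with $d\langle M\rangle\le CQ\,dt$. So there is $\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, the process $V=e^{\varepsilon Q}$ satisfies
\begin{align}\label{eq:lyap}
 dV\le(C_\varepsilon-V)dt+\varepsilon V\,dM .
\end{align}
For deterministic data, localization gives $\E V_t\le e^{-t}V_0+C_\varepsilon$. By stationarity and Jensen's inequality,
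\begin{align*}
 \int(V\wedge n)\,d\mu\le\int\big((e^{-t}V+C_\varepsilon)\wedge n\big)\,d\mu .
\end{align*}
Letting $t\to\infty$ and then $n\to\infty$ gives $\E e^{\varepsilon_0Q}\le C$.

Fix $\varepsilon=\varepsilon_0/3$. Then $\E[V^2Q]\le C$. Integrating \eqref{eq:lyap} and using the It\^o isometry, we obtain
\begin{align}\label{eq:Vavg}
 \E\Big(\int_{-n}^0V\,dt-C_\varepsilon n\Big)_+^2\le Cn .
\end{align}

\emph{Step 2: the numbers $H_k$.} For $\gamma\ge1$, let $z_t=\int_{-\infty}^te^{-\gamma(t-s)}dW_s$ and $v=\omega-z$. Then \eqref{eq:v} holds with $f=-u\cdot\nabla z+(\gamma-\alpha+\nu\Delta)z$. By \eqref{eq:BS2},
\begin{align*}
 \|f\|_{C^{1/2}}\le\varphi:=C(Q^{1/2}+\gamma)|z|_E,
\end{align*}
with $C$ independent of $\gamma$. Let $s\to-\infty$ in \eqref{eq:FK}. By stationarity the first term tends to zero in probability, so $\|v_t\|_{L^\infty}\le\int_{-\infty}^te^{-\alpha(t-s)}\varphi_s\,ds$. Thus \eqref{eq:Hk} holds with
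\begin{align}\label{eq:defH}
 H_k=1+\sup_{[k,k+1]}|z|_E+e^\alpha\int_{-\infty}^{k+1}e^{-\alpha(k+1-s)}\varphi_s\,ds .
\end{align}
Put $\theta'=2\theta e^\alpha/\alpha$. By Jensen's inequality,
\begin{align*}
 e^{\theta H_k}\le C\sup_{[k,k+1]}e^{2\theta|z|_E}+C\int_{-\infty}^{k+1}e^{-\alpha(k+1-s)}e^{\theta'\varphi_s}ds .
\end{align*}
By Young's inequality, $e^{\theta'\varphi}\le V+\exp(C_3(|z|_E^2+\gamma|z|_E))$, where $C_3\ge2\theta$ does not depend on $\gamma$. Hence
\begin{align}\label{eq:HY}
 e^{\theta H_k}\le C\sum_{j\le k}e^{-\alpha(k-j)}\Big(Y_j+\int_j^{j+1}V\,dt\Big),\qquad Y_j=\sup_{[j,j+1]}e^{C_3(|z|_E^2+\gamma|z|_E)}.
\end{align}

\emph{Step 3: concentration.} Fix $\gamma>2C_3$. Each coordinate of $z$ has variance $1/(2\gamma)$, so Gaussian concentration for the supremum gives $\E Y_0^2<\infty$. The spectral gap of $z$ gives $|\operatorname{Cov}(Y_0,Y_j)|\le Ce^{-\gamma(j-1)}$ for $j\ge1$. So $\sum_{j=-n}^{-1}Y_j$ has mean and variance at most $Cn$.

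Sum \eqref{eq:HY} over $-n\le k<0$. The terms with $j<-n$ have a sum that is bounded in $L^2(\Prb)$, uniformly in $n$. By \eqref{eq:Vavg} and Chebyshev's inequality, there is $\Gamma$ with
\begin{align*}
 \Prb\Big(\sum_{k=-n}^{-1}e^{\theta H_k}>\tfrac12\Gamma n\Big)\le\frac Cn .
\end{align*}
Apply this to all powers of two $n\ge m$. It follows that \eqref{eq:avg} fails with probability at most $C/m$. Proposition \ref{prop:holder} now gives \eqref{eq:typical}.
\end{proof}

\section{Shifts of the Noise and Their Cost}\label{sec:shift}

In this section $\nu=0$. A \emph{control} is a piecewise constant function $g$ with values in $E$. It acts through the path $W=\int_0^\cdot g$. We need one shift that brings the solution into the set \eqref{eq:seed}, and a second one that keeps it near $\Omega$.

\begin{Prop}\label{prop:entry}
Let $\lambda\ge\lambda_0$. There is a control $g_0$ on $[0,1]$ with the following property. For all $h\in(\sigma,1)$ and $M>0$, there are $T_0\in\NN$ and $\eta>0$ such that
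\begin{align*}
 \|\omega_{T_0}-\Omega-\phi_\lambda\|_{C^\sigma}\le\lambda^{-3}
\end{align*}
whenever $\|\omega_0\|_{C^h}\le M$ and $\sup_{[0,T_0]}|W-W^0|_E\le\eta$. Here $W^0_t=\int_0^{(t-T_0+1)_+}g_0$.
\end{Prop}

\begin{Prop}\label{prop:hold}
Let $\lambda\ge\lambda_0$. There are finite $I(\lambda)\ge0$ and $C_\lambda$ such that, for every integer $T\ge1$, the following event has probability at least $e^{-I(\lambda)T}$: the Brownian path $W$ is $\lambda$-admissible on $[0,T]$, with a corrector satisfying $\sup_t\|z_t\|_{L^2}\le C_\lambda$. If $(1,0),(0,1)\in\cK$, one can take $I(\lambda)=C\lambda^2$.
\end{Prop}

We first prove a variant of the controllability theorem of Agrachev and Sarychev \cite{AS}, by the scaling argument of \cite{GHM}. The extra information we need is that the time integral of the solution is small.

\begin{Lem}\label{lem:control}
Let $\omega_0$ and $y$ be smooth with mean zero, and let $m\in\NN$ and $\varepsilon>0$. There are $t\le\varepsilon$ and a control on $[0,t]$ such that
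\begin{align*}
 \|\omega_t-\omega_0-y\|_{C^m}+\int_0^t\|\omega_s\|_{C^m}ds\le\varepsilon .
\end{align*}
\end{Lem}

\begin{proof}
Let $\cA$ be the set of $y$ for which this holds for all $\omega_0$, $m$ and $\varepsilon$. It is closed in $C^\infty$. It contains $E$, as one sees by taking $g=y/t$ with $t\to0$. It is closed under addition: concatenate two controls, choosing the second one first, and use Proposition \ref{prop:classical}(ii).

We claim that $\RR y\subset\cA$ implies $-B(y,y)\in\cA$. Let $\omega$ be the unforced solution with datum $\omega_0+y/\tau$. Then $s\mapsto\tau\omega_{\tau s}$ solves the unforced equation with friction $\tau\alpha$ and datum $y+\tau\omega_0$. Its Taylor expansion at $s=\tau$ gives, in every $C^m$,
\begin{align*}
 \omega_{\tau^2}=\omega_0+y/\tau-B(y,y)+O(\tau),\qquad\int_0^{\tau^2}\|\omega_s\|_{C^m}ds=O(\tau).
\end{align*}
Precede this step by a control that adds $y/\tau$, and follow it by one that adds $-y/\tau$. Letting $\tau\to0$ proves the claim.

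Suppose that $\cA$ contains the modes with wave vectors $k$ and $l$. For $y=a\cos(k\cdot x+\vartheta)+\cos(l\cdot x+\vartheta')$ we compute
\begin{align*}
 B(y,y)=a\,(k^\perp\cdot l)\big(|l|^{-2}-|k|^{-2}\big)\sin(k\cdot x+\vartheta)\sin(l\cdot x+\vartheta').
\end{align*}
The real numbers $a,\vartheta,\vartheta'$ are arbitrary. If $k^\perp\cdot l\neq0$ and $|k|\ne|l|$, sums of such terms give every mode with wave vector $k+l$. By Assumption \ref{ass:sat}, $\cA$ contains all trigonometric polynomials with mean zero. These are dense.
\end{proof}

\begin{Lem}\label{lem:periodic}
Let $\lambda\ge\lambda_0$. There is a $1$-periodic control $g_1$ such that $\int_0^\cdot g_1$ is $\lambda$-admissible for every $T$, with $\kappa/2$ in place of $\kappa$ in \eqref{eq:adm}. The corrector $z^0$ can be taken $1$-periodic and independent of $T$.
\end{Lem}

\begin{proof}
Fix a large integer $n$. Start at $\Omega$, and apply the control of Lemma \ref{lem:control} with $y=(e^{\alpha/n}-1)\Omega$. Then use the zero control until time $1/n$. Call the resulting solution $\bar\omega$, and put $d=\bar\omega_{1/n}-\Omega$.

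The unforced solution from $e^{\alpha/n}\Omega$ is $e^{\alpha(1/n-s)}\Omega$. So, as $\varepsilon\to0$ and $m\to\infty$ in Lemma \ref{lem:control},
\begin{align*}
 \|d\|_{C^2}\to0,\qquad\int_0^{1/n}\|\bar\omega_s-\Omega\|_{C^2}ds\le C\lambda n^{-2}+o(1).
\end{align*}
Put $z^0_s=\bar\omega_s-\Omega-nsd$. It vanishes at $s=0$ and at $s=1/n$. Its residual is
\begin{align*}
 F^0=nd+\alpha nsd+B(\bar\omega,\bar\omega)-B(\bar\omega-nsd,\bar\omega-nsd),
\end{align*}
which tends to zero in $L^1(0,1/n;C^1)$. Extend the control and $z^0$ with period $1/n$. The left side of \eqref{eq:adm} is then at most $C\lambda^2/n+o(1)$. Choose first $n$, and then $\varepsilon$ and $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entry}]
By Lemma \ref{lem:control}, there is a control that takes $0$ to within $\lambda^{-3}/3$ of $\Omega+\phi_\lambda$ in $C^\sigma$, in time at most $1$. Precede it by the zero control to obtain $g_0$ on $[0,1]$.

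An unforced solution has the form $e^{-\alpha t}\tilde\omega((1-e^{-\alpha t})/\alpha)$, where $\tilde\omega$ solves the Euler equations without friction. The bound in Proposition \ref{prop:classical}(i) also holds for $\alpha=0$. So $\|\omega_t\|_{C^h}\le C(M,h)e^{-\alpha t}$ as long as there is no force. By Proposition \ref{prop:classical}(i), if $T_0$ is large, the path $W^0$ takes every datum with $\|\omega_0\|_{C^h}\le M$ to within $2\lambda^{-3}/3$ of the target. The same proposition, applied on $[0,T_0]$, provides $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hold}]
Write $W=\int_0^\cdot g_1+\beta$ and take $z=z^0+\beta$. The residual is
\begin{align*}
 F=F^0-B(\Omega+z^0,\beta)-B(\beta,\Omega+z^0)-B(\beta,\beta)-\alpha\beta .
\end{align*}
By Lemma \ref{lem:periodic}, $W$ is $\lambda$-admissible whenever $\beta\in A_{\varrho,T}$, provided that $\varrho=\varrho(\lambda)$ is small. Lemma \ref{lem:cost} gives the first assertion, with $I(\lambda)=\frac12\int_0^1|g_1|_E^2+C\varrho^{-2}$.

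Now suppose that $(1,0),(0,1)\in\cK$, so that $\Omega\in E$. Write $W_t=\alpha\Omega t+\beta_t$, and set
\begin{align*}
 \cL y=B(\Omega,y)+B(y,\Omega)+\alpha y,\qquad z=\beta^{(0)}-\cL\beta^{(1)}+\cL^2\beta^{(2)}.
\end{align*}
The linear terms in the residual telescope, leaving $F=-\cL^3\beta^{(2)}-B(z,z)$. All these functions lie in one finite-dimensional space, independent of $\lambda$, and each application of $\cL$ costs a factor $C\lambda$.

Take $\varrho=\varepsilon/\lambda$ with $\varepsilon\le1$. If $\beta\in A_{\varrho,T}$, then
\begin{align*}
 \|z\|_{C^2}\le C(\varrho+\lambda\varrho^3+\lambda^2\varrho^5)\le C\varepsilon\lambda^{-1},\qquad
 \|F\|_{C^1}\le C(\lambda^3\varrho^5+\varepsilon^2\lambda^{-2})\le C\varepsilon\lambda^{-2}.
\end{align*}
So $W$ is $\lambda$-admissible for a small $\varepsilon$ that does not depend on $\lambda$. Lemma \ref{lem:cost} gives the rate $\frac12\alpha^2|\Omega|_E^2+C\varepsilon^{-2}\lambda^2\le C\lambda^2$.
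\end{proof}

\section{Main Result}\label{sec:main}

We can now combine the regularity of typical samples with the two shifts.

\begin{Thm}\label{thm:main}
Let $\alpha>0$ and suppose that Assumption \ref{ass:sat} holds. The following statements hold for every $\nu\in[0,1]$ and every stationary measure $\mu$ of \eqref{eq:main}. All constants, and the function $Z$, are independent of $\nu$ and $\mu$.
\begin{itemize}
\item[(i)] The bound \eqref{eq:typical} holds. In particular, the median of $|\delta_r\omega|$ is at most $Cr^{h_*}$, and $\sum_{|k|>N}|\hat\omega_k|^2=O(N^{-2h_*})$ almost surely.
\item[(ii)] There is a function $Z$ with $Z(p)/p\to0$ as $p\to\infty$ such that, for each $p\ge1$ and some $r_p\in(0,1/2)$,
\begin{align}\label{eq:lower}
 S_p(r)\ge r^{Z(p)}\quad\text{whenever }0<r\le r_p\text{ and }\nu\le r^{50}.
\end{align}
If $(1,0),(0,1)\in\cK$, then $Z(p)\le C\sqrt p$.
\item[(iii)] There are $C,N_0$ such that $\mathcal Z(N)\ge N^{-C}$ whenever $N\ge N_0$ and $\nu\le N^{-200}$.
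\item[(iv)] There is $p_0>2$ such that, for $p\ge p_0$, $0<q<p$ and $r$ as in \eqref{eq:lower},
\begin{align*}
 \frac{S_p(r)^{1/p}}{S_q(r)^{1/q}}\ge c_{p,q}\big(\log(1/r)\big)^{1/q-1/p}.
\end{align*}
\end{itemize}
\end{Thm}

\begin{proof}
Item (i) follows from Proposition \ref{prop:typical} and the inequality $\|\Pi^N\omega\|_{L^2}\le CN^{-h_*}\|\omega\|_{C^{h_*}}$. Note also that \eqref{eq:HY} gives $\|\omega\|_{L^\infty}$ moments of all orders, so every $S_p(r)$ is finite.

Choose $M$ with $\mu(\|\omega\|_{C^{h_*}}\le M)\ge1/2$. Let $\lambda\ge\lambda_1:=\max\{\lambda_0,\alpha/h_*\}$, so that $\sigma<h_*$. In Steps 1--4, constants may depend on $\lambda$ and $p$.

\emph{Step 1: the event.} Take $T_0$, $\eta$ and $W^0$ from Proposition \ref{prop:entry} with $h=h_*$. Given a small $r$, let $T$ be the least integer with $e^{-\lambda T/2}\le r/2$. Then $e^{-\lambda T/2}\ge cr$.

Let $\omega_0\sim\mu$ be independent of $W$. Let $\mathcal D$ be the intersection of three events:
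\begin{itemize}
\item $\|\omega_0\|_{C^{h_*}}\le M$;
\item $\sup_{[0,T_0]}|W-W^0|_E\le\eta$;
\item $W_{T_0+\cdot}-W_{T_0}$ belongs to the event constructed in Proposition \ref{prop:hold}.
\end{itemize}
They are independent, so
\begin{align}\label{eq:PD}
 \Prb(\mathcal D)\ge ce^{-I(\lambda)T}.
\end{align}

Solve the viscous and the inviscid equations with the datum $\omega_0$ and the path $W$. Denote their values at time $T_0+T$ by $\omega^\nu$ and $\omega^0$. The law of $\omega^\nu$ is $\mu$. On $\mathcal D$, Proposition \ref{prop:front} applies to $\omega^0$ and provides the points $x^\pm$.

\emph{Step 2: the front survives a small viscosity.} On $\mathcal D$ we estimate the right side of \eqref{eq:visc}. On $[0,T_0]$ we use Proposition \ref{prop:classical}(i). Afterwards we use \eqref{eq:contr} and the bound on the corrector. This gives
\begin{align}\label{eq:err}
 \|\omega^\nu-\omega^0\|_{H^{-1}}\le C(\nu T)^{1/2}e^{2\lambda T}\le Ce^{-10\lambda T},
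\end{align}
because $\nu\le r^{50}\le Ce^{-25\lambda T}$.

Recall that $\|\omega^0\|_{C^\sigma}\le C\lambda$ and $\alpha/\sigma=4\lambda$. So there is a radius $\ell=ce^{-4\lambda T}\le r/4$ such that
\begin{align*}
 |\omega^0(x)-\omega^0(x^\pm)|\le\tfrac14\lambda^{-2}e^{-\alpha T}\quad\text{for }|x-x^\pm|\le\ell .
\end{align*}
Let $\chi^\pm$ be smooth probability densities on these two discs, obtained by rescaling and translating one fixed function. Then $\|\chi^\pm\|_{L^\infty}+\|\nabla\chi^\pm\|_{L^2}\le C\ell^{-2}$ and $\|\chi^\pm\|_{L^2}\le C\ell^{-1}$. By \eqref{eq:err}, for small $r$,
\begin{align}\label{eq:test}
 \langle\omega^\nu,\chi^+-\chi^-\rangle\ge\tfrac12\lambda^{-2}e^{-\alpha T}-Ce^{-2\lambda T}\ge\tfrac14\lambda^{-2}e^{-\alpha T}\quad\text{on }\mathcal D .
\end{align}

\emph{Step 3: structure functions.} Points of the two discs are at most $r$ apart. By Jensen's inequality and \eqref{eq:test}, on $\mathcal D$,
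\begin{align*}
 \iint_{|x-x'|\le r}|\omega^\nu(x)-\omega^\nu(x')|^p\,dx\,dx'
 &\ge c\ell^4\iint|\omega^\nu(x)-\omega^\nu(x')|^p\chi^+(x)\chi^-(x')\,dx\,dx'\\
 &\ge c\ell^4e^{-p\alpha T}.
\end{align*}
Take expectations and use \eqref{eq:PD}. This gives
\begin{align}\label{eq:Sp}
 S_p(r)\ge ce^{-(I(\lambda)+16\lambda+p\alpha)T}\ge c\,r^{32+2(I(\lambda)+p\alpha)/\lambda}.
\end{align}
Define $Z$ by \eqref{eq:Z}, and choose $\lambda$ so that the exponent in \eqref{eq:Sp} is at most $Z(p)-1$. Then \eqref{eq:lower} holds for $r_p$ small.

For every $\lambda\ge\lambda_1$ we have $\limsup_pZ(p)/p\le2\alpha/\lambda$. Hence $Z(p)/p\to0$. If $I(\lambda)=C\lambda^2$, the choice $\lambda=\lambda_1\sqrt p$ gives $Z(p)\le C\sqrt p$ with $C$ independent of $p$. This proves (ii).

\emph{Step 4: the spectrum.} Take $\lambda=\lambda_1$ and $r=N^{-4}$. On $\mathcal D$ we have $\|\omega^\nu\|_{H^{-1}}\le C$, and therefore $\|\nabla\Pi_N\omega^\nu\|_{L^\infty}\le CN^3$. It follows that
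\begin{align*}
 |\langle\Pi_N\omega^\nu,\chi^+-\chi^-\rangle|\le CN^3r=Cr^{1/4}.
\end{align*}
This is negligible in \eqref{eq:test}, since $e^{-\alpha T}\ge cr^{2\alpha/\lambda}\ge cr^{1/8}$. Thus $\|\Pi^N\omega^\nu\|_{L^2}\ge c\ell e^{-\alpha T}$ on $\mathcal D$. Together with \eqref{eq:PD}, this proves (iii).

\emph{Step 5: flatness.} Let $L=\log(1/r)$. By \eqref{eq:typical}, $\Prb(|\delta_r\omega|>r^{h_*/2})\le C/L$. H\"older's inequality then gives
\begin{align*}
 S_q(r)\le r^{qh_*/2}+S_p(r)^{q/p}(C/L)^{1-q/p}.
\end{align*}
Choose $p_0$ so that $Z(p)\le ph_*/4$ for $p\ge p_0$. By \eqref{eq:lower}, the first term is at most $r^{qh_*/4}S_p(r)^{q/p}$. This proves (iv).
\end{proof}

\begin{Rmk}
Although the force is a trigonometric polynomial, item (iii) shows that $\E\|\omega\|_{H^m}^2=\infty$ for large $m$ when $\nu=0$. For small $\nu>0$ it gives $\E\|\omega\|_{H^m}^2\ge\nu^{-(2m-C)/200}$.
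\end{Rmk}

\section{Implications for Bounded Forces}\label{sec:bounded}

The logarithm in \eqref{eq:typical} comes from the tails of $e^{\theta H_k}$. For a bounded force it can be replaced by a power.

Let $\mathfrak m$ be a probability measure on $L^1(0,1;E)$ with full support. Assume that it is carried by bounded functions, and that $\int e^{a\|\xi\|_{L^1}}\mathfrak m(d\xi)<\infty$ for all $a$. The Wiener measure is an example. Let $\xi_k$, $k\in\ZZ$, be independent, each with the law $\mathfrak m$ conditioned on $\|\xi\|_{L^1}\le R$. Consider \eqref{eq:main} with
\begin{align*}
 \pd_tW=\xi_k(t-k)\quad\text{for }k\le t<k+1 .
\end{align*}
At integer times the solution is a Markov chain. It preserves a large ball of $L^\infty$. This ball is compact in $H^{-1}$ and the chain is Feller on it, so stationary measures exist. We define $S_p$ and $\mathcal Z$ from these measures as before.

\begin{Thm}\label{thm:bounded}
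Let $\alpha>0$ and suppose that Assumption \ref{ass:sat} holds. There are $h_*>0$ and $R_0$ such that, for each $R\ge R_0$, there are $0<q_0<2<p_0$ with the following property. For every $\nu\in[0,1]$ and every stationary measure,
\begin{align}
 S_q(r)&\le Cr^{h_*q}&&\text{for }0<q\le q_0,\ 0<r\le1,\label{eq:b1}\\
 S_p(r)&\ge r^{h_*p/2}&&\text{for }p\ge p_0,\ 0<r\le r_p,\ \nu\le r^{50}.\label{eq:b2}
\end{align}
Moreover $S_p(r)\le C_pr^{h_*q_0}$ for all $p\ge q_0$. In the range of \eqref{eq:b2} we have $S_p(r)/S_2(r)^{p/2}\ge r^{-c_p}$ with $c_p>0$. Finally,
\begin{align*}
 N^{-C}\le\mathcal Z(N)\le CN^{-h_*q_0}\quad\text{for }N\ge N_0,\ \nu\le N^{-200}.
\end{align*}
The constants may depend on $R$, but not on $\nu$ or on the measure.
\end{Thm}

\begin{proof}
\emph{Upper bounds.} For a stationary solution take $z=0$, $v=\omega$ and $f=\pd_tW$. Define $H_k$ by \eqref{eq:defH} with $\varphi=C|f|_E$. By Jensen's inequality,
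\begin{align*}
 e^{\theta H_k}\le C\sum_{j\le k}e^{-\alpha(k-j)}Y_j,\qquad Y_j=e^{C\|\xi_j\|_{L^1}},
\end{align*}
with $C$ independent of $R$. The $Y_j$ are independent and bounded by $e^{CR}$. Their mean is at most $\int e^{C\|\xi\|_{L^1}}d\mathfrak m$, which does not depend on $R$.

By Hoeffding's inequality there is $\Gamma$, independent of $R$, such that \eqref{eq:avg} fails with probability at most $C_Re^{-c_Rm}$. Proposition \ref{prop:holder} then gives an exponent $h_*$, also independent of $R$, with
\begin{align*}
 \mu\big(\|\omega\|_{C^{h_*}}>M\big)\le C_RM^{-2q_0}
\end{align*}
for some $q_0=q_0(R)\in(0,1)$. This proves \eqref{eq:b1}.

Since $\|\omega\|_{L^\infty}\le CR$, the upper bound for $p\ge q_0$ follows. The mean of $|e^{ik\cdot y}-1|^2$ over $|y|\le1/N$ is bounded below when $|k|>N$. Hence $\mathcal Z(N)\le CS_2(1/N)\le CN^{-h_*q_0}$.

\emph{Lower bounds.} Fix $\lambda\ge\lambda_0$ with $2\alpha/\lambda\le h_*/4$. The controls $g_0$ and $g_1$ of Proposition \ref{prop:entry} and Lemma \ref{lem:periodic} then do not depend on $R$. Let $R_0$ exceed their norms in $L^1(0,1;E)$. For $R\ge R_0$, every $L^1$ neighborhood of $0$, of $g_0$ or of $g_1$ has positive probability.

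In particular, the condition on $W$ in Proposition \ref{prop:entry} has positive probability. Suppose next that $T$ consecutive $\xi_k$ lie in a small fixed neighborhood of $g_1$. The corresponding path is then $\lambda$-admissible, with corrector $z^0$ and residual $F^0+f-g_1$. So \eqref{eq:PD} holds with some finite $I$ in place of $I(\lambda)$.

Steps 2--4 in the proof of Theorem \ref{thm:main} use nothing else about the law of the force. They give the lower bound on $\mathcal Z(N)$, and also
\begin{align*}
 S_p(r)\ge c\,r^{32+2I/\lambda+h_*p/4}.
\end{align*}
This implies \eqref{eq:b2} for large $p$.

Finally, by H\"older's inequality, $S_2^{1/2}\le S_{q_0}^{a/q_0}S_p^{(1-a)/p}$ for some $a\in(0,1)$. Hence
\begin{align*}
 \frac{S_p^{1/p}}{S_2^{1/2}}\ge\bigg(\frac{S_p^{1/p}}{S_{q_0}^{1/q_0}}\bigg)^a\ge c\,r^{-ah_*/2}.
\end{align*}
After decreasing $r_p$, this is the claimed bound on the flatness.
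\end{proof}

\section{Outlook}\label{sec:outlook}

Several parts of the physical picture remain unproved.

The first is the formula \eqref{eq:prediction}. We sustain one particular family of flows, so \eqref{eq:Z} bounds the exponents only from above. For the same reason we reach only flatness factors of high order. Low moments, such as the fourth, should be governed by small fluctuations of the stretching rate about its typical value. Our shifts give no information on these.

The second is a power-law upper bound on $S_2(r)$ for white noise. A burst of amplitude $H$ is expected to have probability about $e^{-cH^2}$, whereas Lemma \ref{lem:barrier} allows it to stretch at the rate $e^{CH}$. We therefore cannot exclude that rare bursts make the mean spectrum shallower than that of a typical sample. The question appears to be tied to the possibility of double exponential growth for the Euler equations.

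Third, we have made no attempt to optimize the cutoff $r\ge\nu^{1/50}$. The expected viscous scale is $\nu^{1/2}$. To approach it, one should follow the front within the viscous equation instead of comparing with the inviscid one.

Finally, our constants degenerate as $\alpha\to0$. It would be very interesting to show that $\zeta_2\to0$ in this limit, which would recover the exponent of the Kraichnan--Batchelor spectrum.

\begin{footnotesize}
\begin{thebibliography}{BCPW20}

\bibitem[AS06]{AS} A. Agrachev and A. Sarychev. Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing. \emph{Comm. Math. Phys.} 265, 2006.

\bibitem[BFZ26]{BFZ} R. Bai, C. Feng and H. Zhao. Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise. arXiv:2606.29352, 2026.

\bibitem[Bat69]{Bat} G. K. Batchelor. Computation of the energy spectrum in homogeneous two-dimensional turbulence. \emph{Phys. Fluids} 12, 1969.

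\bibitem[BBP22]{BBP} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number. \emph{Comm. Pure Appl. Math.} 75, 2022.

\bibitem[BCPW20]{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber. Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 237, 2020.

\bibitem[Ber00]{Ber} D. Bernard. Influence of friction on the direct cascade of the 2d forced turbulence. \emph{Europhys. Lett.} 50, 2000.

\bibitem[BF14]{BF14} H. Bessaih and B. Ferrario. Inviscid limit of stochastic damped 2D Navier--Stokes equations. \emph{Nonlinearity} 27, 2014. arXiv:1212.0509.

\bibitem[BF20]{BF20} H. Bessaih and B. Ferrario. Invariant measures for stochastic damped 2D Euler equations. \emph{Comm. Math. Phys.} 377, 2020. arXiv:1909.00424.

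\bibitem[BCMV02]{BCMV} G. Boffetta, A. Celani, S. Musacchio and M. Vergassola. Intermittency in two-dimensional Ekman--Navier--Stokes turbulence. \emph{Phys. Rev. E} 66, 2002.

\bibitem[BE12]{BE} G. Boffetta and R. E. Ecke. Two-dimensional turbulence. \emph{Annu. Rev. Fluid Mech.} 44, 2012.

\bibitem[Bor13]{Bor} A. Boritchev. Sharp estimates for turbulence in white-forced generalised Burgers equation. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem[BKS20]{BKS} O. Butkovsky, A. Kulik and M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.} 30, 2020.

\bibitem[CL03]{CL} X. Chen and W. V. Li. Quadratic functionals and small ball probabilities for the $m$-fold integrated Brownian motion. \emph{Ann. Probab.} 31, 2003.

\bibitem[Che98]{Che} M. Chertkov. On how a joint interaction of two innocent partners (smooth advection and linear damping) produces a strong intermittency. \emph{Phys. Fluids} 10, 1998.

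\bibitem[CR07]{CR} P. Constantin and F. Ramos. Inviscid limit for damped and driven incompressible Navier--Stokes equations in $\RR^2$. \emph{Comm. Math. Phys.} 275, 2007.

\bibitem[Den09]{Den} S. Denisov. Infinite superlinear growth of the gradient for the two-dimensional Euler equation. \emph{Discrete Contin. Dyn. Syst.} 23, 2009.

\bibitem[Fri95]{Fri} U. Frisch. \emph{Turbulence: The Legacy of A. N. Kolmogorov}. Cambridge University Press, 1995.

\bibitem[GHM18]{GHM} N. Glatt-Holtz, D. Herzog and J. Mattingly. Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations. \emph{Ann. PDE} 4, 2018.

\bibitem[GM20]{GM} N. Glatt-Holtz and C. Mondaini. Mixing rates for Hamiltonian Monte Carlo algorithms in finite and infinite dimensions. arXiv preprint, March 2020.

\bibitem[G\v SV15]{GSV} N. Glatt-Holtz, V. \v Sver\'ak and V. Vicol. On inviscid limits for the stochastic Navier--Stokes equations and related models. \emph{Arch. Ration. Mech. Anal.} 217, 2015.

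\bibitem[HM06]{HM} M. Hairer and J. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.

\bibitem[HMS11]{HMS} M. Hairer, J. Mattingly and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149, 2011.

\bibitem[KNV07]{KNV} A. Kiselev, F. Nazarov and A. Volberg. Global well-posedness for the critical 2D dissipative quasi-geostrophic equation. \emph{Invent. Math.} 167, 2007.

\bibitem[Kra67]{Kra} R. H. Kraichnan. Inertial ranges in two-dimensional turbulence. \emph{Phys. Fluids} 10, 1967.

\bibitem[Kup11]{Kup} A. Kupiainen. Ergodicity of two dimensional turbulence. S\'eminaire Bourbaki, \emph{Ast\'erisque} 339, 2011.

\bibitem[MB02]{MB} A. Majda and A. Bertozzi. \emph{Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

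\bibitem[Mar86]{Mar} C. Marchioro. An example of absence of turbulence for any Reynolds number. \emph{Comm. Math. Phys.} 105, 1986.

\bibitem[NOAG00]{NOAG} K. Nam, E. Ott, T. M. Antonsen and P. N. Guzdar. Lagrangian chaos and the effect of drag on the enstrophy cascade in two-dimensional turbulence. \emph{Phys. Rev. Lett.} 84, 2000.

\bibitem[TOAG05]{TOAG} Y.-K. Tsang, E. Ott, T. M. Antonsen and P. N. Guzdar. Intermittency in two-dimensional turbulence with drag. \emph{Phys. Rev. E} 71, 2005.

\bibitem[Zla15]{Zla} A. Zlato\v s. Exponential growth of the vorticity gradient for the Euler equation on the torus. \emph{Adv. Math.} 268, 2015.

\end{thebibliography}
\end{footnotesize}

\end{document}
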